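\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}
\usepackage{enumerate}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Ncal}{\mathcal{N}}
\newcommand{\Lcal}{\mathcal{L}}
\newcommand{\Rcal}{\mathcal{R}}
\newcommand{\Bcal}{\mathcal{B}}
\newcommand{\Vcal}{\mathcal{V}}
\newcommand{\Ecal}{\mathcal{E}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\intr}{\operatorname{int}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\abs}[1]{\left\lvert#1\right\rvert}
\newcommand{\norm}[1]{\left\|#1\right\|}

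\title[Minimal surfaces of infinite genus with smooth boundary]{Minimal surfaces of infinite genus spanning smooth Jordan curves in $\R^3$ by desingularizing boundary contacts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We use gluing methods to construct $C^\infty$ Jordan curves in $\R^3$ which bound connected, orientable, embedded minimal surfaces of finite area and infinite genus.
The set of boundary points where the handles accumulate can be prescribed to be any nonempty, compact, nowhere dense subset of the circle parametrizing the curve, so it can have positive length.
The total curvature of the curve can be made less than $4\pi+\varepsilon$ for any $\varepsilon>0$.
The surfaces desingularize a minimal disc which touches its own boundary along an arc.
Each handle is modeled on an embedded minimal surface bounded by a straight line, and for this reason it can be inserted without bending the boundary.
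\end{abstract}

\maketitle

\section{Introduction}

\subsection*{The general framework}

A basic question about Plateau's problem is whether a minimal surface spanning a Jordan curve must have finite topological type.
For curves with a singular point it need not.
Courant \cite{Courant} described, and Fleming \cite{Fleming} established, a rectifiable Jordan curve in $\R^3$ whose surface of least area has infinite genus.
White (see \cite{WhiteBridge} and \cite[Theorem 48]{WhiteLectures}) found a curve, smooth except at one point, which bounds embedded minimal surfaces of every genus, finite or infinite.
These examples are built with thin bridges, and each bridge forces the curve to turn through a definite angle. The singular point therefore cannot be removed.

For smooth curves in $\R^3$ the known results point toward finiteness.
Allard \cite{Allard} proved regularity at boundary points of density $1/2$.
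Hardt and Simon \cite{HS} proved that an oriented area minimizing surface with smooth boundary is smooth and embedded up to the boundary, and so has finite genus.
Ekholm, White, and Wienholtz \cite{EWW} obtained regularity with no minimizing hypothesis when the total curvature of the curve is at most $4\pi$.

Other ambient spaces are better understood.
De Lellis, De Philippis, and Hirsch \cite{DDH}, addressing a question of Almgren, constructed an area minimizing surface of infinite genus with smooth boundary. Their surface has codimension two, and the ambient metric is a smooth perturbation of the Euclidean metric on $\R^4$.
For minimizers of any codimension the regular boundary points are dense \cite{DDHM}.
Recently Bernstein and Ketover \cite{BK} showed that a great circle in $\Sph^3$ bounds embedded nonorientable minimal surfaces of arbitrarily large finite genus.

To our knowledge the classical case has remained open: \emph{can a smooth Jordan curve in Euclidean three-space bound a minimal surface of infinite genus?}
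In this article we show that it can, even if the surface is required to be embedded, orientable, and of finite area (see the Main Theorem \ref{mainthm}).
We can moreover prescribe the boundary points at which the genus is infinite, as any nonempty compact nowhere dense set.
Taking a single point, we see that isolated boundary singularities of embedded minimal surfaces need not be removable.
Taking a Cantor set of positive length, we see that boundary regularity can fail on a set of positive measure.
In all cases the total curvature can be kept below $4\pi+\varepsilon$, so these phenomena begin at the threshold of \cite{EWW}.

Our construction has a parallel in the work of Kapouleas and Wiygul \cite{KW}, who extended the desingularization method of \cite{Kap} to Clifford tori meeting along great circles.
They fix in advance a \emph{scaffolding} of geodesics which the surface must contain, and they use Euclidean models containing the corresponding straight lines.
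Only perturbations which are odd across these lines then occur.
This removes the kernel of the Jacobi operator on the models, as they prove by cutting the models into hemispheres and comparing Dirichlet and Neumann spectra in the manner of Montiel and Ros \cite{MR}.

Here the boundary curve itself plays the role of the scaffolding.
It is not a geodesic and our surfaces have no symmetry.
At small scales, however, the curve is a straight line, and the Dirichlet condition has the same effect as odd reflection.
The singularities we resolve are points where the boundary touches an interior sheet of the surface.
Our model is bounded by a line and desingularizes the union of a plane and a half-plane through that line.
Inserting it creates a handle and leaves the nearby boundary exactly as it was.
We can therefore insert infinitely many handles while the boundary curves converge smoothly.

\subsection*{Outline of the approach}

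On the model the Dirichlet condition leaves just one bounded Jacobi field, the translation along the line.
This field decays too slowly to obstruct the linearized equation in a space of functions growing like $r^{3/2}$.
On the surface being desingularized the same weight produces finitely many obstructions.
We remove them by moving a distant arc of the boundary, within a finite-dimensional space of smooth deformations.
Small changes of the boundary were also allowed by Mazzeo, Pacard, and Pollack \cite{MPP} in their interior connected sum construction.

Each gluing moves the interior sheet, and could destroy the contacts needed later.
To prevent this we first let the surface protrude slightly through the sheet, then glue, and finally trim the protrusion back to the new curve of intersection.

\subsection*{Organization of the presentation}

Section \ref{necks} describes the model necks and their Jacobi fields.
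Section \ref{configurations} introduces the configurations to be desingularized and gives an explicit one.
The initial surfaces are defined and estimated in Section \ref{initial}, and the linearized equation is solved on them in Section \ref{linear}.
In Section \ref{main} we correct the initial surfaces to minimality, iterate, and pass to the limit.
Section \ref{further} contains some remarks and questions.

\subsection*{Notation and conventions}

Smooth means $C^\infty$, up to the boundary when there is one.
For an oriented surface immersed in $\R^3$ we write $g$, $\nu$, $A$, and $H$ for the induced metric, unit normal, second fundamental form, and mean curvature.
We normalize $H$ so that its linearization under normal variations is the Jacobi operator $\Lcal=\Delta+\abs{A}^2$.
If $g=e^{2\phi}\abs{dz}^2$ on a minimal surface, then
\begin{equation}\label{conformal}
e^{2\phi}\Lcal=\Delta_z+\Vcal,\qquad \Vcal=\abs{\nabla_z\nu}^2 .
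\end{equation}

Given a positive weight function $r$ on the surface and $\beta\in\R$, we write $C^{k,1/2}_\beta$ for the space defined by the norm
\begin{equation}
\norm{u}_{k,\beta}:=\sup_x\; r(x)^{-\beta}\norm{u:C^{k,1/2}(B_x,r^{-2}g)},
\end{equation}
where $B_x$ is the unit ball about $x$ in the metric $r^{-2}g$.
We fix a smooth function $\psi:\R\to[0,1]$ with $\psi^{-1}(1)=(-\infty,1]$ and $\psi=0$ on $[2,\infty)$.
We freely use the Schauder and $L^p$ theory of the Dirichlet problem \cite{GT}.

A \emph{double pair} of a map is a pair of distinct points with the same image, and that image is a \emph{double point}.
We will use the following elementary fact several times.

\begin{remark}\label{pairs}
Suppose maps of a compact surface with boundary converge in $C^1$ to an immersion.
Then they are eventually injective on balls of a fixed radius.
Hence their double pairs can accumulate only at double pairs of the limit.
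\end{remark}

\section{The model necks}\label{necks}

Fix $\theta\in(0,2\pi/3)$. We define a line, a plane, and a half-plane by
\begin{equation}
\ell:=\R e_2,\qquad P:=\{x_3=0\},\qquad Q:=\ell+[0,\infty)(\cos\theta,0,\sin\theta),
\end{equation}
and we give $P$ and $Q$ the unit normals $n_P:=-e_3$ and $n_Q:=(\sin\theta,0,-\cos\theta)$.
The angle between these normals is $\theta$.
On the punctured half-cylinder
$\{\omega=\xi+i\eta:\xi\ge0,\ \eta\in\R/2\pi\Z\}\setminus\{0\}$
we define
\begin{equation}\label{Y}
Y:=\Re\bigl(w\cos\theta-\kappa\sinh\omega,\;\; iw-i\kappa\sinh\omega,\;\;(w-2\omega)\sin\theta\bigr),
\end{equation}
where
$$
w:=\coth\frac\omega2=\frac{\sinh\xi-i\sin\eta}{\cosh\xi-\cos\eta},
\qquad \kappa:=2(1+\cos\theta).
$$
We call the image $\Ncal=\Ncal_\theta$ of $Y$ the \emph{neck} of angle $\theta$.
Its union with its reflection through $\ell$ is a complete immersed minimal surface of genus zero and total curvature $-8\pi$.
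Such surfaces are known, having been classified by L\'opez \cite{Lopez}, and up to scaling the parameter $\theta$ is that of the L\'opez--Ros deformation \cite{LR}.
We verify directly the properties we need.

\begin{prop}\label{neck}
The map $Y$ is a proper minimal embedding with $\partial\Ncal=\ell$. Moreover the following hold.
\begin{enumerate}[(i)]
\item The stereographic projection of the Gauss map is $\tan(\theta/2)/(2\cosh\omega-1)$.
\item For some $R>0$ the neck is the union of a compact annulus, called its core, and two ends
$$
\{x+\varphi_E(x)n_E\;:\;x\in E,\ \abs{x}\ge R\},\qquad E\in\{P,Q\}.
$$
The normal tends to $n_E$ on the end over $E$.
\item We have $\varphi_P\ge1$, $\varphi_Q=0$ on $\ell$, and for a constant $c_\theta$
$$
\varphi_P=2\sin\theta\,\log\abs{x}+c_\theta+O(\abs{x}^{-1}),\qquad \varphi_Q=O(\abs{x}^{-1}),
$$
where the derivatives of order $j$ of the error terms are $O(\abs{x}^{-1-j})$.
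\end{enumerate}
\end{prop}

\begin{proof}
Let $(\phi_1,\phi_2,\phi_3)$ be the $\omega$-derivative of the triple in \eqref{Y}, and put $c=\cosh\omega$.
Since $dw/d\omega=1/(1-c)$, we find
$$
\phi_1+i\phi_2=\frac{1-\cos\theta}{c-1},\qquad
\phi_1-i\phi_2=-(1+\cos\theta)\frac{(2c-1)^2}{c-1},\qquad
\phi_3=-\sin\theta\,\frac{2c-1}{c-1}.
$$
Thus $\sum\phi_j^2=0$ and $\phi_1+i\phi_2$ never vanishes, so $Y$ is a conformal minimal immersion.
Its Gauss map is $\phi_3/(\phi_1-i\phi_2)$, which gives (i) and the limits of the normal.

As $\xi\to\infty$ we have
$$
Y_1+iY_2=-\tfrac\kappa2e^{\overline\omega}+\cos\theta+O(e^{-\xi}),\qquad Y_3=(1-2\xi)\sin\theta+O(e^{-\xi}).
$$
As $\omega\to0$, that is as $w\to\infty$ in $\{\Re w\ge0\}$, we have
$$
Y=(\Re w)(\cos\theta,0,\sin\theta)-(\Im w)e_2+O(\abs{w}^{-1}).
$$
The errors are real analytic functions of $e^{-\omega}$ and of $1/w$ respectively.
On $\{\xi=0\}$ we have $Y=(\cot\frac\eta2+\kappa\sin\eta)\,e_2$.
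Because $Y$ is an immersion, this is a diffeomorphism from $\{0<\eta<2\pi\}$ onto $\ell$.
Properness, (ii), and (iii) follow.

It remains to show that $Y$ is injective on $\{\xi>0\}$ and omits $\ell$ there.
The functions $Y_1,Y_3$ are even in $\eta$, and $Y_2$ is a positive multiple of $\sin\eta$.
So it suffices to prove that $(Y_1,Y_3)$ is injective and nonvanishing on $T:=\{\xi>0,\ 0\le\eta\le\pi\}$.
Consider
$$
F:=Y_1-Y_3\cot\theta=2\xi\cos\theta-\kappa\sinh\xi\cos\eta .
$$
For fixed $\xi>0$ this increases strictly in $\eta\in[0,\pi]$, between the values $2\xi\cos\theta\mp\kappa\sinh\xi$.
Since $\theta<2\pi/3$ we have $\kappa>2\abs{\cos\theta}$. As $\xi$ grows, the lower value therefore decreases strictly from $0$ to $-\infty$, and the upper value increases strictly from $0$ to $\infty$.
Hence each level set of $F$ in $T$ is a single arc, parametrized by $\xi$ in a half-line, with at most its initial point on $\partial T$.

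In the interior of $T$ we have $\Im\cosh\omega>0$. By (i), $\nu_2\ne0$ there, so $(F,Y_3)$ is a local diffeomorphism.
Thus $Y_3$ is strictly monotone along each level arc of $F$, which proves injectivity.
Finally, as $\xi\to0$ the arc $\{F=0\}$ tends to a point $i\eta_0$ with $0<\eta_0<\pi$, where $Y_3=0$.
By monotonicity $Y_3\neq0$ on this arc.
\end{proof}

The coordinate $z=e^{-\omega}$ identifies $\Ncal$ with the closed unit disc $\overline\Ncal$ punctured at $0$ and $1$.
By \ref{neck}(i) the Gauss map, and so the operator \eqref{conformal}, extends smoothly to $\overline\Ncal$.
The next proof follows the partition method used in \cite{MR,KW}.

\begin{lemma}\label{kernel}
The Dirichlet kernel of $\Delta_z+\Vcal$ on $\overline\Ncal$ is spanned by $\nu_2$.
\end{lemma}

\begin{proof}
The Jacobi field $\nu_2$ vanishes on $\ell$, so it belongs to the kernel.
The operator commutes with $\eta\mapsto-\eta$, so we may treat odd and even solutions separately.
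The function $\cosh$ maps the interior of $T$ conformally onto the upper half-plane.
By \ref{neck}(i) the Gauss map therefore takes it conformally onto an open hemisphere, and takes the side $\{\xi=0\}$ to a proper arc $\alpha$ of the equator.
A solution becomes an $H^1$ solution of $\Delta u+2u=0$ on the hemisphere, vanishing on $\alpha$.

An odd solution vanishes on the whole equator.
The first Dirichlet eigenvalue of the hemisphere is $2$ and is simple, so the solution is a multiple of $\nu_2$.

An even solution satisfies the Neumann condition off $\alpha$.
Let $\mu_1\le\mu_2\le\cdots$ be the eigenvalues of this mixed problem.
The function $\nu_2$ is admissible, has Rayleigh quotient $2$, and violates the Neumann condition. Hence $\mu_1<2$.
Suppose $\mu_2\le2$. Then some nonzero combination of the first two eigenfunctions has mean zero and Rayleigh quotient at most $2$.
The Neumann spectrum of the hemisphere begins with $0,2,2,6$, so this combination is a linear combination of $\nu_1$ and $\nu_3$.
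But it also vanishes on $\alpha$, which is impossible.
Thus $\mu_1<2<\mu_2$, and there is no nonzero even solution.
\end{proof}

\section{The initial configurations}\label{configurations}

\subsection*{Boundary contacts}

\begin{definition}\label{contact}
A \emph{configuration} is a smooth minimal immersion $X:\Sigma\to\R^3$ of a compact connected oriented surface, such that $\partial\Sigma$ is a circle and $\gamma:=X|_{\partial\Sigma}$ is an embedding.
A point $p\in\partial\Sigma$ is a \emph{contact} if $X^{-1}(X(p))=\{p,p'\}$ for an interior point $p'$, and the angle between $\nu(p)$ and $\nu(p')$ lies in $(0,2\pi/3)$.
\end{definition}

Near a contact $p$ we define the \emph{height} $\varrho$ to be the composition of $X$ with the signed distance to the image of a small neighborhood of $p'$.
The two tangent planes differ, so $d\varrho(p)\ne0$.

\begin{definition}\label{rest}
A contact $p$ is \emph{simple} if, for one choice of the sign of $\varrho$, the inward derivative of $\varrho$ at $p$ is positive and $\varrho|_{\partial\Sigma}$ has a nondegenerate local minimum at $p$.

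A configuration \emph{rests on itself along} a compact set $J\subsetneq\partial\Sigma$ if
\begin{enumerate}[(i)]
\item $X$ is injective on $\Sigma\setminus J$,
\item every point of $J$ is a contact, and
\item $X$ extends as a minimal immersion across a neighborhood of $J$ in $\partial\Sigma$.
\end{enumerate}
\end{definition}

Suppose $X$ rests on itself along $J$.
Since $X$ is locally injective and $\Sigma$ is compact, the map $p\mapsto p'$ is continuous on $J$.
Its image $J^\dagger$ is thus a compact subset of $\intr\Sigma$, and $X$ embeds a neighborhood of it.
By (i), the height has no zeros on $\Sigma\setminus J$ near $J$, and we choose its sign to be positive there.
Its inward derivative is then positive along $J$.
Let $s$ be a smooth retraction to $\partial\Sigma$ of a collar in the extended surface.
Over a neighborhood $U$ of $J$ in $\partial\Sigma$, with $\overline U\ne\partial\Sigma$, the pair $(s,\varrho)$ gives coordinates on the extended surface near the boundary. In these coordinates
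\begin{equation}\label{coords}
\Sigma=\{\varrho\ge e(s)\},\qquad e\ge0,\qquad e^{-1}(0)=J,
\end{equation}
for a smooth function $e$.
In particular $J^\dagger$ lies on finitely many disjoint smooth compact arcs in $\intr\Sigma$, corresponding to arcs of $\{\varrho=0\}$. Consequently
\begin{equation}\label{connected}
X(\Sigma)\setminus X(J)\ \text{ is a connected embedded surface with boundary.}
\end{equation}

\subsection*{A disc resting on itself}

Our example is nearly planar. Near one boundary point it resembles the half of Enneper's surface bounded by a line, which was studied by White \cite{WhiteEnneper}.

\begin{prop}\label{disc}
For every $\varepsilon>0$ there is a configuration which rests on itself along an arc, and whose boundary has total curvature less than $4\pi+\varepsilon$.
\end{prop}

\begin{proof}
Let $G$ be the polynomial with $G(0)=0$ and $G'(z)=\frac13(1-2z^2)^2$. For $t>0$ define $X_t:\C\to\C\times\R$ by
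$$
X_t=(Z,h),\qquad Z=z^3+t^2\overline{G(z)},\qquad h=t\Im(z^2-z^4).
$$
This map is harmonic, it satisfies $Z_z\overline{Z_{\bar z}}+h_z^2=0$, and $Z_z$ and $Z_{\bar z}$ have no common zero.
So it is a conformal minimal immersion. It maps the real axis into a straight line.
It has the same double pairs as $\widehat X_t:=(Z,h/t)$, which as $t\to0$ converges smoothly on compact sets to
$$
\widehat X_0=\bigl(z^3,\ \Im(z^2-z^4)\bigr).
$$
This limit is an immersion except at $0$.

\emph{The limit domain.}
Two distinct points of the closed upper half-plane with equal cubes have the form $e^{\pi i/6}v$ and $e^{5\pi i/6}v$, where $v=\abs{v}e^{ia}\neq0$ and $\abs{a}\le\pi/6$.
The third components of $\widehat X_0$ at these points differ by
$$
\sqrt3\,\Re(v^2-v^4)=\sqrt3\,\bigl[(\abs{v}^2-\abs{v}^4)\cos2a+\abs{v}^4(\cos2a-\cos4a)\bigr].
$$
For $\abs v\le1$ this is positive except at $v=1$.
Its gradient at $v=1$ is nonzero, so near there the two sheets cross transversally, along the curve
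$$
\abs{v}=\rho(a):=(\cos2a/\cos4a)^{1/2}=1+O(a^2).
$$

Start with the half-disc $\{\abs z\le1,\ \Im z\ge0\}$.
The image of its boundary under $z^3$ has total curvature $\frac\pi2+3\pi+\frac\pi2=4\pi$.
We modify the half-disc in three ways.
First we round off the two corners, convexly in the $z^3$-plane, which does not change the total curvature.
Next we push the boundary outward near $e^{5\pi i/6}$ by a $C^2$-small amount, so that this point becomes interior.
Last, for small $\delta>0$, we replace the boundary near $e^{\pi i/6}$ by the curve
$$
\abs v=b(a):=1+\psi(\abs a/\delta)(\rho(a)-1).
$$
This change is small in $C^1$, bounded in $C^2$, and supported in $\abs a\le2\delta$, so it alters the total curvature by $O(\delta)$.
We obtain a smooth domain $\Omega$ for which the image of $\partial\Omega$ under $z^3$ has total curvature less than $4\pi+\varepsilon/2$.
The double pairs of $\widehat X_0$ in $\Omega$ are exactly those with $\abs v=\rho(a)$ and $\abs a\le\delta$.
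Each consists of a boundary point and an interior point.

\emph{The perturbation.}
By transversality the crossing curve persists for $\widehat X_t$. On the first sheet it is given by $\abs v=\rho_t(a)$, where $\rho_t\to\rho$ smoothly.
Define $\Omega_t$ by replacing $b$ with $b+\psi(\abs a/2\delta)(\rho_t-\rho)$.
For small $t$ this domain meets the curve $\abs v=\rho_t(a)$ exactly in the boundary arc $J=\{\abs a\le\delta\}$.

We claim that for small $t$ the map $X_t$ has no other double pairs in $\Omega_t$.
Otherwise, by Remark \ref{pairs}, there are double pairs $(z_1,z_2)\to(0,0)$ along a sequence $t\to0$.
Put $\lambda=\max(\abs{z_1},\abs{z_2},t)$.
Along a subsequence the maps $(\lambda^{-3}Z(\lambda z),\lambda^{-2}h(\lambda z)/t)$ converge smoothly on compact sets to
$$
E_c(z)=(z^3+c\bar z,\ \Im z^2),\qquad c=\lim t^2/3\lambda^2\ge0 .
$$
Write $z=x+iy$ with $y\ge0$.
On the curve $\{xy=k,\ y>0\}$, for any $k\in\R$, we have $\Im(z^3+c\bar z)=3k^2/y-y^3-cy$. This has negative derivative in $y$, and it is negative when $k=0$.
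On $\{y=0\}$ the function $z^3+c\bar z=x^3+cx$ is real and increasing.
So $E_c$ is injective on the closed upper half-plane, and it is an immersion there except at $0$ when $c=0$.
By injectivity, $z_1/\lambda$ and $z_2/\lambda$ subconverge to a common point. This point has modulus $1$ if $c=0$.
In either case $E_c$ is an immersion there, contradicting Remark \ref{pairs}.

At the points of $J$ and at their partners the normals of $X_t$ are distinct, by transversality.
They all tend to $e_3$, because $z^3$ preserves orientation.
So $X_t|_{\Omega_t}$ rests on itself along $J$ for small $t$.
Its boundary is straight near $z=0$, and elsewhere converges smoothly to the regular plane curve considered above.
This gives the bound on the total curvature.
\end{proof}

\section{The initial surfaces}\label{initial}

In this section and the next we fix a configuration $X:\Sigma\to\R^3$, simple contacts $p_1,\dots,p_N$, and an open arc $I\subset\partial\Sigma$ whose closure contains none of them.
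The configuration may have other double points.
We set $\Sigma^*:=\Sigma\setminus\bigcup_i\{p_i,p_i'\}$.
Constants $c,C>0$ depend on these data, but not on the small parameter $\tau>0$.
We describe the construction at one contact $p$, and it is performed in the same way at each.

\subsection*{Definition and basic properties}

Let $\theta$ be the angle between $\nu(p)$ and $\nu(p')$.
Since the contact is simple, the boundary is tangent to the sheet through $p'$.
After an isometry of $\R^3$ we may therefore assume that $X(p)=0$, that the tangent plane at $p'$ is $P$, that the tangent half-plane at $p$ is $Q$, and that
\begin{equation}\label{normals}
(\nu(p'),\nu(p))=\pm(n_P,n_Q).
\end{equation}
Choose a local diffeomorphism $\Theta$ of $\R^3$, with $\Theta(0)=0$ and $d\Theta(0)=\id$, which near $0$ takes $Q$ onto the image of a neighborhood of $p$.
It takes $\ell$ to the boundary curve.
Then neighborhoods of $p'$ and $p$ are parametrized by
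\begin{equation}\label{sheets}
\Theta\bigl(x+\sigma_E(x)n_E\bigr),\qquad x\in E,\quad \abs x\le3r_0,
\end{equation}
for $E=P$ and $E=Q$ respectively, where $\sigma_Q=0$ and $\sigma_P=O(\abs x^2)$.
We take $r_0$ so small that all these neighborhoods are disjoint in $\Sigma$ and miss $\overline I$.
Because the contact is simple, we may also assume that $\sigma_P(x)\ge c\abs x^2$ for $x\in\ell$.

Put $\varphi_E^\tau(x):=\tau\varphi_E(x/\tau)$, and for $R\tau\le\abs x\le3r_0$ define
\begin{equation}\label{fE}
f_E:=\psi(\abs x/r_0)\,\varphi^\tau_E+\bigl(1-\psi(\abs x/R\tau)\bigr)\,\sigma_E .
\end{equation}
Since $\varphi_P\ge1$, we have
\begin{equation}\label{gap}
f_Q=0\quad\text{and}\quad f_P\ge c\,(\tau+\abs x^2)\qquad\text{on }\ell .
\end{equation}

\begin{definition}
The \emph{initial surface} $\widetilde X_\tau:\Sigma_\tau\to\R^3$ is obtained from $X$ as follows. At each of the chosen contacts we replace the two pieces \eqref{sheets} by the image under $\Theta$ of the union of the core of $\tau\Ncal_\theta$ and the two graphs $\{x+f_E(x)n_E\}$.
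\end{definition}

The boundary curve of $\widetilde X_\tau$ is exactly that of $X$, and we identify $\partial\Sigma_\tau$ with $\partial\Sigma$ accordingly.
By \eqref{normals} and \ref{neck}(ii), the orientation of $\Sigma$ extends over the necks.
The neck is topologically a half-plane with an interior puncture. So $\Sigma_\tau$ is obtained from $\Sigma$ by joining a neighborhood of each $p_i$ to a neighborhood of $p_i'$ with a tube.

The coordinate $x$ identifies the complement of the cores in $\Sigma_\tau$ with a subset of $\Sigma^*$.
It also identifies each inserted piece with a subset of $\tau\Ncal$.
On $\Sigma^*$ and on $\Ncal$ we fix smooth positive weights $r$, equal to $\abs x$ on the pieces \eqref{sheets} and on the ends respectively.
On $\tau\Ncal$ we use $\tau$ times the weight of $\Ncal$.
These weights agree under the identifications, and so define a weight $r$ on $\Sigma_\tau$ with $c\tau\le r\le C$.

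\subsection*{Estimates}

We write $\Lcal_\tau$, $\Lcal_\Sigma$, and $\Lcal_{\tau\Ncal}$ for the Jacobi operators of $\widetilde X_\tau$, $X$, and $\tau\Ncal$.

\begin{prop}\label{estimates}
For small $\tau$ the following hold.
\begin{enumerate}[(i)]
\item The differences $\Lcal_\tau-\Lcal_{\tau\Ncal}$ on $\{r\le\tau^{1/4}\}$ and $\Lcal_\tau-\Lcal_\Sigma$ on $\{r\ge\tau^{3/4}\}$ tend to zero with $\tau$, as operators from $C^{2,1/2}_{3/2}$ to $C^{0,1/2}_{-1/2}$.
\item The mean curvature $H_\tau$ of $\widetilde X_\tau$ satisfies $\norm{H_\tau}_{0,-1/2}\le C\tau^{1/2}$.
\item If $\norm u_{2,3/2}\le c$, then $\widetilde X_\tau+u\nu$ is an immersion with mean curvature $H_\tau+\Lcal_\tau u+\Ecal(u)$. Here $\Ecal(0)=0$, and for any two such functions
$$
\norm{\Ecal(u)-\Ecal(v)}_{0,-1/2}\le C\bigl(\norm u_{2,3/2}+\norm v_{2,3/2}\bigr)\norm{u-v}_{2,3/2}.
$$
\end{enumerate}
\end{prop}

\begin{proof}
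Dilate a ball $B_y\subset\Sigma_\tau$ by the factor $1/r$, where $r=r(y)$.
On the inserted pieces the dilated immersion differs from that of $\tau\Ncal$ by $O(r)$ in every $C^j$, because $\Theta-\id$ and $\sigma_E$ vanish to second order.
Away from the cores it differs from that of $X$ by $O\bigl(\frac\tau r\log(2+\frac r\tau)\bigr)$, by \ref{neck}(iii).
This proves (i).

It also shows that the dilated pieces have uniformly bounded geometry.
After dilation the function $u$ has $C^{2,1/2}$ norm at most $Cr^{1/2}\norm u_{2,3/2}$.
We apply Taylor's theorem to the mean curvature of the dilated piece and scale back.
This bounds $\Ecal(u)-\Ecal(v)$ on $B_y$ by $r^{-1}(r^{1/2})^2=1$ times the right side of (iii).
Since $1\le Cr^{-1/2}$, (iii) follows.

We turn to (ii). On the cores, and where $\abs x\le2R\tau$, the first comparison gives $H_\tau=O(1)$.
Where $\abs x\ge r_0$ the second gives $H_\tau=O(\tau\abs{\log\tau})$, and $H_\tau=0$ outside the inserted pieces.
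In the remaining region $f=\sigma+\varphi^\tau$, where we drop the subscript $E$.
The mean curvature of the image under $\Theta$ of a graph has the form $a^{ij}(x,f,Df)f_{ij}+b(x,f,Df)$, with smooth $a^{ij}$ and $b$.
It vanishes for $f=\sigma$.
Also $a^{ij}(0,0,D\varphi^\tau)\varphi^\tau_{ij}=0$, because $d\Theta(0)=\id$ and $\tau\Ncal$ is minimal.
Therefore
\begin{multline*}
H_\tau=\bigl[a^{ij}(x,f,Df)-a^{ij}(0,0,D\varphi^\tau)\bigr]\varphi^\tau_{ij}\\
+\bigl[a^{ij}(x,f,Df)-a^{ij}(x,\sigma,D\sigma)\bigr]\sigma_{ij}
+\bigl[b(x,f,Df)-b(x,\sigma,D\sigma)\bigr].
\end{multline*}
The first bracket is $O(r)$, and $\varphi^\tau_{ij}=O(\tau/r^2)$.
The other two brackets are $O(\abs{\varphi^\tau}+\abs{D\varphi^\tau})$.
So in all regions $H_\tau=O(\tau/r+\tau\abs{\log\tau})$, and the same bound holds for $r\abs{\nabla H_\tau}$.
Multiplying by $r^{1/2}$ and using $c\tau\le r\le C$ gives (ii).
\end{proof}

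\section{The linearized equation}\label{linear}

Conformally, both $\Ncal$ and $\Sigma^*$ are compact surfaces with punctures in the interior and on the boundary.
We first solve the equation near a puncture.

\begin{lemma}\label{local}
Let $\beta=\pm3/2$. Let $D$ be the punctured disc $\{0<\abs z\le\rho\}$ or its upper half, with weight $\abs z$, and let $\Vcal$ be smooth up to $z=0$.
If $\rho$ is small, then $\Delta+\Vcal:C^{2,1/2}_\beta(D)\to C^{0,1/2}_{\beta-2}(D)$ has a bounded right inverse.
For the half-disc it can be chosen with values vanishing on the real axis.
\end{lemma}

\begin{proof}
Extend $f$ boundedly to radius $2\rho$ and cut it off there. For the half-disc, extend it also by odd reflection.
Put $k(\zeta)=\frac1{2\pi}(\log\abs{1-\zeta}+\Re\zeta)$, and integrate with respect to area to define
$$
u(z)=\int k(z/\zeta)f(\zeta)\quad\text{if }\beta=\tfrac32,
\qquad
u(z)=\int k(\zeta/z)f(\zeta)\quad\text{if }\beta=-\tfrac32 .
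$$
The function $k$ is $O(\abs\zeta^2)$ at $0$ and $O(\abs\zeta)$ at infinity.
So both integrals converge absolutely, even over all of $\C$ with $f=\abs\zeta^{\beta-2}$.
By scaling, $\abs u\le C\abs z^\beta\norm f_{0,\beta-2}$.
We have $\Delta u=f$ for $z\ne0$, and $u$ is odd when $f$ is.
Schauder estimates on dyadic annuli or half-annuli now give a right inverse of $\Delta$ whose norm is independent of $\rho$.
Multiplication by $\Vcal$ has norm $O(\rho^2)$ between these spaces, so a Neumann series finishes the proof.
\end{proof}

\subsection*{Solutions on the necks}

\begin{prop}\label{necksol}
There is a bounded linear map $\Rcal_\Ncal:C^{0,1/2}_{-1/2}(\Ncal)\to C^{2,1/2}_{3/2}(\Ncal)$ such that $\Lcal_\Ncal\Rcal_\Ncal f=f$ and $\Rcal_\Ncal f=0$ on $\ell$.
\end{prop}

\begin{proof}
In a conformal coordinate $z$ centered at either puncture, $r$ is comparable to $\abs z^{-1}$ and $g$ to $\abs z^{-4}\abs{dz}^2$.
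By \eqref{conformal}, Lemma \ref{local} with $\beta=-3/2$ solves the equation near the punctures in the required spaces.
After cutting off these solutions and subtracting, we may assume that $f$ is supported in a fixed compact set.
By Lemma \ref{kernel} and the Fredholm alternative on $\overline\Ncal$, there is then a solution in $C^{2,1/2}(\overline\Ncal)$ with zero boundary values, provided $\int_\Ncal f\nu_2=0$.
It can be chosen to depend linearly and boundedly on $f$.

To remove the proviso we use the Jacobi field $Y_2\nu_3-Y_3\nu_2$, which comes from rotation about the $x_1$-axis.
Let $v$ be its product with a cutoff which is supported in the end over $P$ and equals $1$ near infinity there.
Then $v\in C^{2,1/2}_{3/2}$, $v=0$ on $\ell$, and $\Lcal_\Ncal v$ has compact support.
By \ref{neck}(iii), on that end
$$
v=-x_2+O(1),\qquad \nu_2=-2\sin\theta\,x_2\abs x^{-2}+O(\abs x^{-2}),
$$
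with corresponding estimates for the derivatives. Green's formula gives
$$
\int_\Ncal\nu_2\,\Lcal_\Ncal v=\lim_{t\to\infty}\int_{\abs x=t}(\nu_2\,\partial_rv-v\,\partial_r\nu_2)=4\pi\sin\theta\ne0 .
$$
So the proviso can be arranged by subtracting from $f$ a multiple of $\Lcal_\Ncal v$.
\end{proof}

By scaling we obtain a right inverse $\Rcal_{\tau\Ncal}$ on $\tau\Ncal$ with the same norm.

\subsection*{Solutions on the configuration}

The next proof is the duality argument of the Lax--Malgrange approximation theorem.

\begin{prop}\label{confsol}
There are a finite-dimensional space $\Bcal\subset C_c^\infty(I)$ and a bounded linear map $\Rcal_\Sigma:C^{0,1/2}_{-1/2}(\Sigma^*)\to C^{2,1/2}_{3/2}(\Sigma^*)$ such that $\Lcal_\Sigma\Rcal_\Sigma f=f$ and the boundary values of $\Rcal_\Sigma f$ belong to $\Bcal$.
\end{prop}

\begin{proof}
By Lemma \ref{local} with $\beta=3/2$, we may assume that $f\in C^{0,1/2}(\Sigma)$.
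Let $W_0$ be the space of functions in $W^{2,3}(\Sigma)\subset C^1(\Sigma)$ vanishing on $\partial\Sigma$.
Let $W$ be the sum of $W_0$ and the space of smooth functions with boundary values in $C^\infty_c(I)$.
Writing $\partial_n$ for the conormal derivative, define
$$
\mathcal T:W\to L^3(\Sigma)\times\R^{4N},\qquad \mathcal Tu=(\Lcal_\Sigma u,\,ju),\qquad
ju=\bigl(u(p_i'),\,du(p_i'),\,\partial_nu(p_i)\bigr)_{i=1}^N .
$$
The restriction of $\mathcal T$ to $W_0$ is Fredholm.
So $\mathcal T(W)$ contains a closed subspace of finite codimension, and is itself closed.

Suppose $(v,a)\in L^{3/2}(\Sigma)\times\R^{4N}$ annihilates $\mathcal T(W)$.
Attach an exterior collar to $\intr\Sigma$ along $I$, forming a connected open surface $\Sigma^+$.
Extend the metric and the potential of $\Lcal_\Sigma$ smoothly to $\Sigma^+$, and extend $v$ by zero.
A test function on $\Sigma^+\setminus\{p_1',\dots,p_N'\}$ restricts to an element of $W$ in the kernel of $j$.
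Hence $\Lcal_\Sigma v=0$ on this connected set, first as a distribution and then classically.
A solution of such an equation which vanishes on an open set vanishes identically \cite{Aronszajn}. So $v=0$.
Since $j$ is onto, $a=0$ as well.

Thus $\mathcal T$ is onto. It remains onto when restricted to the sum of $W_0$ and the span of finitely many smooth elements of $W$.
Let $\Bcal$ be spanned by their boundary values.
The restricted operator is Fredholm and onto, so it has a bounded right inverse, which we apply to $(f,0)$.
By Schauder theory the resulting function $u$ is bounded in $C^{2,1/2}(\Sigma)$ in terms of $f$.
It vanishes together with its gradient at every $p_i$ and $p_i'$, and so it is bounded in $C^{2,1/2}_{3/2}(\Sigma^*)$.
\end{proof}

\subsection*{Global solutions}

We patch the two inverses with logarithmic cutoffs, a standard device (see for example \cite{DK}).

\begin{prop}\label{globalsol}
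For small $\tau$ there is a linear map $\Rcal_\tau:C^{0,1/2}_{-1/2}(\Sigma_\tau)\to C^{2,1/2}_{3/2}(\Sigma_\tau)$, of norm at most $C$, such that $\Lcal_\tau\Rcal_\tau f=f$ and the boundary values of $\Rcal_\tau f$ belong to $\Bcal$.
\end{prop}

\begin{proof}
Write $r=\tau^t$, and define functions on $\Sigma_\tau$ by
$$
\chi=1-\psi(10t-\tfrac72),\qquad \chi_1=1-\psi(10t-2),\qquad \chi_2=\psi(10t-5).
$$
Then $\chi_1\chi=\chi$ and $\chi_2(1-\chi)=1-\chi$.
The function $\chi_1$ is supported in $\{r\le\tau^{3/10}\}$, and $\chi_2$ in $\{r\ge\tau^{7/10}\}$.
In the metric $r^{-2}g$ the derivatives of all three functions are $O(1/\abs{\log\tau})$.
Set
$$
\widetilde\Rcal f=\chi_1u_1+\chi_2u_2,\qquad u_1=\Rcal_{\tau\Ncal}(\chi f),\qquad u_2=\Rcal_\Sigma((1-\chi)f),
$$
where $u_1$ is defined separately on each neck.
This map is uniformly bounded, and its boundary values lie in $\Bcal$. Moreover
$$
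\Lcal_\tau\widetilde\Rcal f-f=[\Lcal_\tau,\chi_1]u_1+[\Lcal_\tau,\chi_2]u_2
+\chi_1(\Lcal_\tau-\Lcal_{\tau\Ncal})u_1+\chi_2(\Lcal_\tau-\Lcal_\Sigma)u_2 .
$$
The commutator terms have norm at most $C\norm f_{0,-1/2}/\abs{\log\tau}$.
The other two are $o(1)\norm f_{0,-1/2}$ by \ref{estimates}(i).
So for small $\tau$ we can take $\Rcal_\tau=\widetilde\Rcal(\Lcal_\tau\widetilde\Rcal)^{-1}$.
\end{proof}

\section{The main theorem}\label{main}

\subsection*{Desingularizing finitely many contacts}

\begin{prop}\label{glue}
Let $X:\Sigma\to\R^3$ be a configuration with simple contacts $p_1,\dots,p_N$.
For all small $\tau$ there is a configuration $X_\tau:\Sigma_\tau\to\R^3$, such that the following hold as $\tau\to0$.
\begin{enumerate}[(i)]
\item $X_\tau|_{\partial\Sigma}\to X|_{\partial\Sigma}$ in $C^\infty(\partial\Sigma)$.
\item $X_\tau\to X$ smoothly on compact subsets of $\Sigma^*$, and the areas converge.
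\item There is a ball about each $X(p_i)$, independent of $\tau$, containing no double point of $X_\tau$.
\end{enumerate}
\end{prop}

\begin{proof}
By Propositions \ref{estimates} and \ref{globalsol}, the map $u\mapsto-\Rcal_\tau(H_\tau+\Ecal(u))$ is a contraction of a ball of radius $C\tau^{1/2}$ in $C^{2,1/2}_{3/2}(\Sigma_\tau)$.
Let $u$ be its fixed point. Then $X_\tau:=\widetilde X_\tau+u\nu$ is a minimal immersion, and
\begin{equation}\label{usmall}
\abs u+r\abs{\nabla u}\le C\tau^{1/2}r^{3/2}.
\end{equation}
The boundary values of $u$ tend to zero in the fixed finite-dimensional space $\Bcal$.
They are supported in $I$, near which $\widetilde X_\tau=X$. This proves (i).
Elliptic regularity shows that $X_\tau$ is smooth, and gives the smooth convergence in (ii).
The region $\{r\le\rho\}$ has area at most $C\rho^2$, so the areas converge.

Suppose (iii) fails at a contact $p$.
We work in the coordinates given by $\Theta$.
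Along a sequence $\tau\to0$ there are then double points $y\to0$.
Since $X^{-1}(0)=\{p,p'\}$, their preimages lie in the piece inserted at $p$, and $r\to0$ there.
By \eqref{usmall}, the maps $\tau^{-1}X_\tau$ converge in $C^1$ on compact sets to the proper embedding of $\Ncal$.
Remark \ref{pairs} therefore forces $\abs y/\tau\to\infty$.

So both preimages lie on the graphical parts, with $\abs x/\abs y\to1$.
After dilation by $1/\abs y$, the parts with $\abs y/4\le\abs x\le4\abs y$ converge in $C^1$ to the inclusions of an annulus in $P$ and a half-annulus in $Q$.
Hence one preimage lies on each part, and $y/\abs y$ approaches $\ell$.

The part over $Q$ has its edge exactly on $\ell$, and its derivative in the direction $(\cos\theta,0,\sin\theta)$ converges to that vector. Therefore
\begin{equation}\label{wedge}
y_3\ge\tfrac12\sin\theta\,\abs{y_1}.
\end{equation}
Near $y$ the part over $P$ is a graph $x_3=-f(x_1,x_2)$ with $Df=o(1)$. By \eqref{usmall} and Young's inequality,
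$$
\abs{f-f_P}\le C\tau^{1/2}\abs x^{3/2}\le C\tau^{1/4}(\tau+\abs x^2).
$$
So \eqref{gap} gives $f(0,y_2)>0$, and consequently $y_3<o(1)\abs{y_1}$.
This contradicts \eqref{wedge}.
\end{proof}

\subsection*{The inductive step}

By a \emph{handle} we mean a compact connected embedded subsurface of genus one.

\begin{prop}\label{step}
Let $X$ rest on itself along $J$, with image $M$ and boundary $\gamma$.
Let $K\subset\intr J$ be nonempty, compact, and nowhere dense.
Let $O$ be a bounded open neighborhood of $\gamma(J)$ in $\R^3$, and let $\varepsilon>0$ and $k\ge1$.

Then there is a configuration, with image $\widehat M$ and with boundary $\widehat\gamma$ defined on the same circle, which rests on itself along a set $\widehat J$.
There is also a diffeomorphism $\Phi$ of $\R^3$, equal to the identity outside a compact set, with $\norm{\Phi-\id}_{C^k}<\varepsilon$. These have the following properties.
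\begin{enumerate}[(i)]
\item $K\subset\intr\widehat J$, $\widehat J\subset J$, and $\widehat J$ lies within distance $\varepsilon$ of $K$.
\item $\widehat\gamma=\Phi\circ\gamma$, and $\widehat M\setminus\Phi(O)=\Phi(M\setminus O)$ with orientations.
\item $\lvert\area\widehat M-\area M\rvert<\varepsilon$.
\item There are finitely many handles in $(\widehat M\cap\Phi(O))\setminus\widehat\gamma(\widehat J)$ such that, for each $s\in K$, one of them lies in the ball of radius $\varepsilon$ about $\widehat\gamma(s)$.
\end{enumerate}
\end{prop}

\begin{proof}
We use the coordinates \eqref{coords}, shrinking $U$ so that $\gamma(\overline U)\subset O$.
Since $K$ is compact and nowhere dense, there are finitely many disjoint closed arcs $I_j\subset\intr J\setminus K$ such that each ball of radius $\varepsilon/2$ centered on $\gamma(K)$ contains some $\gamma(I_j)$.
Let $F$ consist of two interior points from each $I_j$.
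Choose an open set $V\supset K$ whose closure lies in $\intr J\setminus\bigcup I_j$ and within distance $\varepsilon$ of $K$.
Then choose $h\in C_c^\infty(U)$ such that
\begin{itemize}
\item $h<-1$ on $K$, and $h>1$ on $\partial V$;
\item $h\ge0$ outside $V$, and $h>0$ on $J\setminus(V\cup F)$;
\item $h=0$ and $h''>0$ at the points of $F$.
\end{itemize}

\emph{Moving the boundary.}
For small $\delta>0$, replace $\Sigma$ over $U$ by $\{\varrho\ge e+\delta h\}$.
This is possible by \ref{rest}(iii), and gives a configuration $X^\delta$.
Near $\gamma(J)$ the extended surface consists of just two embedded sheets, which meet along $\{\varrho=0\}$.
So the double pairs of $X^\delta$ correspond to the points $(s,0)$ with $e(s)+\delta h(s)\le0$.
These are simple contacts at the points of $F$, together with points over the compact set $V\cap\{h\le0\}$.

\emph{Gluing.}
Apply Proposition \ref{glue} to $X^\delta$ and the contacts in $F$, obtaining $X^\delta_\tau$.
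By \ref{glue}(ii), \ref{glue}(iii), and Remark \ref{pairs}, for small $\tau$ all its double pairs are intersections of the two sheets over $V$.
Over a neighborhood of $\overline V$ both sheets converge smoothly to those of $X^\delta$ as $\tau\to0$.
Let $\widehat\varrho$ be the height of one perturbed sheet over the other.
Then $(s,\widehat\varrho)$ are again coordinates there, and the surface is $\{\widehat\varrho\ge\widehat e(s)\}$, where $\widehat e/\delta\to h$ smoothly as $\tau\to0$.
In particular, for small $\tau$ we have $\widehat e<-\delta$ on $K$ and $\widehat e>\delta$ near $\partial V$.

\emph{Trimming.}
Fix a smooth function $\vartheta$ on $\R$ such that $\vartheta(t)\ge\max(t,0)$, $\vartheta^{-1}(0)=(-\infty,-1]$, and $\vartheta(t)=t$ for $t\ge1$.
Over $V$ we keep only the part
$$
\{\widehat\varrho\ge\delta\,\vartheta(\widehat e/\delta)\}.
$$
Nothing changes near $\partial V$, so the new boundary is smooth.
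Call the resulting immersion $\widehat X$, and parametrize its boundary $\widehat\gamma$ by $s$.
Its only double pairs come from the boundary points in the compact set
$$
\widehat J:=\{s\in V:\widehat e(s)\le-\delta\}.
$$
These are contacts, since the angle condition is open.
The surface extends across a neighborhood of $\widehat J$, because a strip of positive width was removed there.
So $\widehat X$ rests on itself along $\widehat J$, and (i) holds.

\emph{Closeness.}
Now let $\delta\to0$, and choose $\tau=\tau(\delta)$ so small that $\widehat e/\delta\to h$ smoothly and all the errors in \ref{glue}(i) and (ii) tend to zero.
The first and third operations move the boundary by $O(\delta)$ in every $C^j$.
Hence $\widehat\gamma\to\gamma$ smoothly, and (iii) holds for small $\delta$.

Choose open sets with $\gamma(\overline U)\subset O''\Subset O'\Subset O$.
On $X^{-1}(\R^3\setminus O'')$ the map $X$ is an embedding and $\widehat X\to X$ smoothly.
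Using fixed linear extension operators, extend $\widehat X-X$ from this part of $M$, and $\widehat\gamma-\gamma$ from the boundary curve, to compactly supported vector fields.
Patch the two fields with a fixed cutoff, using the first outside $O'$ and the second near $\overline{O''}$.
They agree along the curve wherever both are used.
Let $\Phi$ be the identity plus the patched field.
Then $\Phi\to\id$ smoothly, $\widehat\gamma=\Phi\circ\gamma$, and $\widehat X=\Phi\circ X$ on $X^{-1}(\R^3\setminus O')$.
The rest of $\widehat M$ lies arbitrarily near $\overline{O'}$, and so in $\Phi(O)$. This proves (ii).

Finally, for each $j$ take a thin half-disc in $\Sigma$ along $I_j$, and a thin disc about the corresponding arc of $J^\dagger$.
In the new surface these two pieces are joined by two tubes, so together they form a surface of genus one.
It is embedded and misses $\widehat\gamma(\widehat J)$, because $I_j\cap\overline V=\emptyset$. This gives (iv).
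\end{proof}

\subsection*{Passage to the limit}

\begin{theorem}[Main Theorem]\label{mainthm}
Let $K\subset\Sph^1$ be nonempty, compact, and nowhere dense, and let $\varepsilon>0$.
There are a $C^\infty$ embedding $\gamma:\Sph^1\to\R^3$, whose image $\Gamma$ has total curvature less than $4\pi+\varepsilon$, and a minimal surface $M\subset\R^3$ with the following properties.
\begin{enumerate}[(i)]
\item $M$ is a smooth surface with boundary $\Gamma\setminus\gamma(K)$, properly embedded in $\R^3\setminus\gamma(K)$. Its closure is the compact set $M\cup\gamma(K)$.
\item $M$ is connected and oriented, and has finite area.
\item Every neighborhood of every point of $\gamma(K)$ contains infinitely many disjoint handles of $M$. In particular $M$ has infinite genus.
\item $M$ spans $\Gamma$ with multiplicity one, both as a current and as a varifold. That is, for every smooth $1$-form $\alpha$ and every smooth vector field $Z$ on $\R^3$,
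$$
\int_Md\alpha=\int_\Gamma\alpha,\qquad \abs{\int_M\operatorname{div}_MZ}\le\int_\Gamma\lvert Z^\perp\rvert,
$$
where $Z^\perp$ is the component of $Z$ normal to $\Gamma$.
\end{enumerate}
\end{theorem}

\begin{proof}
Start with the configuration of Proposition \ref{disc}. Let $M_0$ be its image, $\gamma_0$ its boundary, and $J_0$ its arc of contacts.
Since $K$ is a proper closed subset of the circle, we can parametrize the boundary by $\Sph^1$ so that $K\subset\intr J_0$.

Suppose $M_n$, $\gamma_n$, and $J_n$ have been constructed.
We choose an open neighborhood $O_n$ of $\gamma_n(J_n)$, lying within distance $2^{-n}$ of it, with $\area(M_n\cap O_n)<2^{-n}$.
For $n\ge1$ we impose two more conditions:
\begin{enumerate}[(a)]
\item $\overline{O_n}\subset\Phi_{n-1}(O_{n-1})$;
\item $\overline{O_n}$ misses a compact connected subset of $M_n$ which contains both $M_n\setminus\Phi_{n-1}(O_{n-1})$ and the handles produced in the previous step.
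\end{enumerate}
The first can be met by \ref{step}(i) and (ii), and the second by \eqref{connected}.
We then apply Proposition \ref{step} with $O=O_n$, $k=n+2$, and a number $\varepsilon_n<2^{-n}$.
This gives $M_{n+1}$, $\gamma_{n+1}$, $J_{n+1}$, and $\Phi_n$.

For $m>n$ write $\Phi_{n,m}=\Phi_{m-1}\circ\dots\circ\Phi_n$, and let $\Phi_{n,n}=\id$.
Fix a small $\delta>0$. We choose each $\varepsilon_m$ so small that
$$
\norm{\Phi_{n,m+1}-\Phi_{n,m}}_{C^{m+2}}<2^{-m}\delta\qquad\text{for all }n\le m .
$$
As $m\to\infty$ the maps $\Phi_{n,m}$ then converge smoothly to a diffeomorphism $\Psi_n$.
We have $\norm{\Psi_n-\id}_{C^2}\le2^{1-n}\delta$ and $\Psi_n=\Psi_{n+1}\circ\Phi_n$.
The smooth embedding $\gamma:=\Psi_n\circ\gamma_n$ is independent of $n$, and is the smooth limit of the $\gamma_m$.
For small $\delta$ its total curvature is less than $4\pi+\varepsilon$.

By (a) and \ref{step}(i), the open sets $\Psi_n(O_n)$ decrease, each contains the closure of the next, and their intersection is $\gamma(K)$.
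By \ref{step}(ii) there is a unique set $M\subset\R^3\setminus\gamma(K)$ such that
\begin{equation}\label{limit}
M\setminus\Psi_n(O_n)=\Psi_n(M_n\setminus O_n)\qquad\text{for every }n .
\end{equation}
All double points of $M_n$ lie in $O_n$. So $M$ is a bounded, oriented, smooth surface, properly embedded in $\R^3\setminus\gamma(K)$, with boundary $\Gamma\setminus\gamma(K)$.
The right side of \eqref{limit} is the smooth limit of the minimal surfaces $\Phi_{n,m}(M_n\setminus O_n)\subset M_m$. Hence $M$ is minimal.
By (b) it is connected.

By (b) again, $\Psi_{n+1}$ carries the handles produced in step $n$ to handles of $M$.
These lie in $\Psi_n(O_n)\setminus\Psi_{n+1}(O_{n+1})$, so handles from different steps are disjoint.
For each $s\in K$, one handle from step $n$ lies within distance $2^{1-n}$ of $\gamma(s)$.
This proves (iii) and completes the proof of (i).

Finally, for $m>n$ the areas of $M_m$ and $M_n$ differ by at most $2^{1-n}$.
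The map $\Phi_{n,m}$ changes areas by a factor $1+O(2^{-n})$, and $\area(M_n\cap O_n)<2^{-n}$. Hence
$$
\area\bigl(M_m\setminus\Phi_{n,m}(M_n\setminus O_n)\bigr)\le C2^{-n},
$$
with $C$ independent of $m$ and $n$.
Together with \eqref{limit}, this shows that $M$ has finite area, and that $M_m\to M$ both as currents and as varifolds.
The formulas in (iv) hold for the compact immersed minimal surfaces $M_m$, by Stokes' theorem and the divergence theorem. They pass to the limit.
\end{proof}

\section{Further results and discussion}\label{further}

\subsection*{Other configurations}

The particular disc of Proposition \ref{disc} was used only to start the induction and to bound the total curvature.
The proof applies to any configuration resting on itself along a set $J$, and to any nonempty compact nowhere dense $K\subset\intr J$.
By taking $k$ larger in the early steps, we obtain curves arbitrarily close in $C^\infty$ to the given boundary which span surfaces satisfying \ref{mainthm}(i)--(iv).

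\subsection*{The constant $4\pi$}

We sketch why known results prevent $4\pi$ from being replaced by a smaller number. Nothing above depends on this remark.
The density estimates of \cite{EWW} apply to varifolds satisfying the inequality in \ref{mainthm}(iv).
If the total curvature is less than $4\pi$, they bound all area ratios by a constant less than $2$, and the density at boundary points by a constant less than $3/2$.
A tangent cone at a boundary point is a cycle modulo $2$ away from the tangent line.
Under these bounds it must be a single half-plane, and \cite{Allard} then gives regularity.

\subsection*{Remaining questions}

The inequality $\mu_1<2$ in the proof of Lemma \ref{kernel} says that the necks are unstable, in agreement with the regularity of minimizers \cite{HS}.
Our construction therefore does not decide whether a smooth curve in $\R^3$ can bound a \emph{stable} embedded minimal surface of infinite genus.
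It also uses cutoff functions along the boundary in an essential way, and so does not apply to real analytic curves.
Finally, the case of a single singular point is the boundary counterpart of the interior isolated singularity problem of Gulliver and Lawson \cite{GL}.
Our method does not reach that problem, because the maximum principle forbids one-sided contact between distinct interior sheets.

\end{document}
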